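\documentclass[10pt, oneside, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\dd{\mathrm{d}}
\newcommand\eps{\varepsilon}
\newcommand\Ec{\mathcal{E}}
\newcommand\Sc{\mathcal{S}}
\newcommand\Kc{\mathcal{K}}
\newcommand\Dc{\mathcal{D}}
\newcommand\Nc{\mathcal{N}}
\newcommand\Tc{\mathcal{T}}
\newcommand\Pc{\mathcal{P}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dive}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Rough solutions and growth of norms for GP]{The Gross-Pitaevskii equation on $\R^3$ above the scaling regularity and subpolynomial growth of Sobolev norms}
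\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the three-dimensional Gross-Pitaevskii equation with non-zero condition at infinity is globally well posed for arbitrary $H^s$ perturbations of a finite energy background, for every $s$ above the scaling exponent $1/2$. We also prove that the Sobolev norms of the gradient grow more slowly than any power of time, and that finite energy solutions send no energy to frequencies growing like a power of time. No smallness or symmetry is assumed. The proof splits the solution into a moving background and a Sobolev remainder, and rests on a Stein-Tomas inequality for weights which solve a continuity equation.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{eq:GP} \tag{GP}
 i\partial_t u+\Delta u=(|u|^2-1)u; \qquad u(0)=u_0,
\end{equation}
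in $\R^3$, for functions whose modulus approaches $1$ at spatial infinity. This is the Gross-Pitaevskii model of a superfluid filling the whole space. Its flow conserves the Ginzburg-Landau energy
\begin{equation}\label{eq:GL} \tag{GL}
 \Ec(u)=\int_{\R^3}|\nabla u|^2+\frac12\int_{\R^3}\left(|u|^2-1\right)^2 .
\end{equation}
We are interested in the exchange of energy between large and small scales. A transfer towards large scales could make rough solutions, which have infinite energy, blow up. A transfer towards small scales, as in quantum turbulence, would make the Sobolev norms of smooth solutions grow.

Global well-posedness is due to B\'ethuel and Saut \cite{BS} in $1+H^1$, to G\'erard \cite{Ge} in the energy space and to Gallo \cite{Ga} around regular backgrounds; see \cite{KOPV} for dimension four. Below the energy space, the best result we know of is that of Pecher \cite{Pe}, who reached $1+H^s(\R^3)$ with $s>5/6$ by the $I$-method of \cite{CKSTT}. The subcritical local theory holds for all $s>1/2$, which leaves open the range $1/2<s\leq 5/6$.

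For the defocusing cubic equation with zero condition at infinity, Su and Zhao \cite{SZ} recently obtained global well-posedness and scattering for all $s>1/2$, from an almost conservation law which is uniform in time. The long time behavior of \eqref{eq:GP} is different. There are traveling waves of every subsonic speed \cite{Ma}, and the background creates quadratic interactions, which Strichartz estimates do not control over long times. Scattering results require small data with additional decay or angular regularity \cite{GHN,GNT}.

Concerning smooth solutions, the methods initiated by Bourgain \cite{Bo96} and Staffilani \cite{St} give polynomial bounds on higher Sobolev norms for nonlinear Schr\"odinger equations in the absence of scattering, see for instance \cite{PTV,So}. The actual rate of growth is one of the problems raised in \cite{Bo00}. We are not aware of any subpolynomial bound for large solutions to \eqref{eq:GP} in $\R^3$.

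In this paper we close the gap $1/2<s\leq5/6$ and prove such a bound. We work in the affine setting in which Chauleur and Kemlin \cite{CK} analyze splitting schemes for \eqref{eq:GP}. The free flow is not an isometry on spaces of non-decaying functions, so that constants accumulate over many time steps. They therefore write $u=\phi+v$ as in \cite{Ga} and propagate only the Sobolev remainder $v$, on which the linear part acts isometrically. We use a similar decomposition over very long times, with a background $\phi$ which follows the low frequencies of the solution. As in \cite{CKSTT,SZ}, the conclusion comes from an almost conservation law and scaling.

Three ingredients are needed. First, the energy density of the background solves a continuity equation with small velocity, and we show that the square root of any such density is a Stein-Tomas weight for fast waves. This is the main new estimate, and it controls the quadratic interactions. Second, a Bogoliubov transformation with variable coefficient removes the only linear coupling between $v$ and $\phi$ which this weight does not dominate. Finally, a finite induction trades a constant factor in frequency for a power of the frequency in time.

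Section~\ref{sec:main} contains the main theorem and the almost conservation law behind it. Section~\ref{sec:linear} gathers the local theory and the linear estimates. The almost conservation law and the theorem are proven in Section~\ref{sec:proof}. Appendix~\ref{app} is devoted to an oscillatory integral with rough phase.

We write $A\lesssim B$ for $A\leq CB$, and specify in each section what $C$ may depend on. The \emph{spectrum} of a function is the support of its Fourier transform in $x$.

\section{Main results}\label{sec:main}

\subsection{Functional framework}

We fix a background $\phi_*$ such that
\begin{equation}\label{eq:FE}\tag{FE}
 \phi_*\in L^\infty(\R^3),\qquad \nabla\phi_*\in H^\infty(\R^3),\qquad |\phi_*|^2-1\in L^2(\R^3),
\end{equation}
for instance $\phi_*=1$, and work in the affine space $\phi_*+H^s(\R^3)$.

Let $\psi$ be a smooth radial function with values in $[0,1]$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. The letters $K,L,M,N$ denote elements of $2^{\mathbb Z}$. Let $P_{\leq K}$ be the Fourier multiplier of symbol $\psi(\xi/K)$, and set $P_{>K}=1-P_{\leq K}$ and $P_K=P_{\leq K}-P_{\leq K/2}$. The energy space is contained in $L^\infty+H^1$ and is stable under addition of $H^1$ functions \cite{Ge}. Hence every $u_0$ of finite energy lies in $\phi_*+H^1$, where $\phi_*=P_{\leq1}u_0$ satisfies \eqref{eq:FE}.

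\subsection{Global solutions and growth of norms}

\begin{theorem}\label{thm:main}
Let $s>1/2$ and $u_0=\phi_*+v_0$, with $\phi_*$ satisfying \eqref{eq:FE} and $v_0\in H^s(\R^3)$.

\medskip
\textbf{(Global well-posedness).} Equation \eqref{eq:GP} has a unique solution $u=\phi_*+v_*$ with
\[ v_*\in C(\R;H^s(\R^3))\cap L^5_{\mathrm{loc}}(\R;L^5(\R^3)). \]
For every $T>0$, the map $v_0\mapsto v_*\in C([-T,T];H^s)$ is Lipschitz on bounded sets.

\medskip
\textbf{(Subpolynomial growth).} For every $\kappa>0$ there is $C=C(\kappa,s,\phi_*,\|v_0\|_{H^s})$ such that
\begin{equation}\label{eq:growth}
 \forall\, t\in\R,\qquad \|\nabla u(t)\|_{H^{s-1}}+\big\||P_{\leq1}u(t)|^2-1\big\|_{L^2}\leq C(1+|t|)^\kappa .
\end{equation}

\textbf{(Energy at high frequencies).} If $s\geq1$, for every $b>0$ there is $C=C(b,\phi_*,\|v_0\|_{H^1})$ such that
\begin{equation}\label{eq:tail}
 \forall\, N\geq1,\qquad \sup_{|t|\leq N^b}\|\nabla P_{>N}u(t)\|_{L^2}\leq\|\nabla P_{>N}u_0\|_{L^2}+CN^{-1/4}.
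\end{equation}
\end{theorem}

\begin{remark}
The exponent $1/2$ is critical for the scaling of the cubic nonlinearity, and the equation with zero condition at infinity is ill posed below it \cite{CCT}. We do not treat the endpoint $s=1/2$, and we do not decide whether the left hand side of \eqref{eq:growth} stays bounded.
\end{remark}

\begin{remark}
For an integer $s\geq2$, estimate \eqref{eq:growth} and Sobolev embeddings bound the Zhidkov norm $\|u(t)\|_{L^\infty}+\|\nabla u(t)\|_{H^{s-1}}$ by $C(1+|t|)^\kappa$. The proof also gives $\|v_*(t)\|_{H^s}\leq C(1+|t|)^{1+\kappa}$. This is the norm of the exact solution which enters the error constants of \cite{CK}, in dimension three and without potential.
\end{remark}

\subsection{A rescaled equation and an almost conservation law}

For $\mu>0$, the function $u^\mu(t,x)=\mu u(\mu^2t,\mu x)$ solves
\begin{equation}\label{eq:GPmu}
 i\partial_tu+\Delta u=F(u),\qquad F(u)\coloneqq(|u|^2-\mu^2)u .
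\end{equation}
The associated energy and Bogoliubov operator are
\[ \Ec_\mu(f)=\int_{\R^3}|\nabla f|^2+\frac12\left(|f|^2-\mu^2\right)^2,\qquad H=\sqrt{-\Delta(2\mu^2-\Delta)}, \]
and we also write $H(\xi)$ for the symbol of $H$. We measure a function by the energy of its low frequencies and the Sobolev norm of its high frequencies:
\[ \Sc(f)^2\coloneqq\Ec_\mu(P_{\leq1}f)+\sum_{K>1}K^{2s}\|P_Kf\|_{L^2}^2 . \]
A solution to \eqref{eq:GPmu} is called \emph{smooth} if it is the rescaling of a solution $\phi_*+v_*$ to \eqref{eq:GP} with $v_*\in C^\infty_tH^\infty_x$.

\begin{proposition}\label{prop:almost}
Let $s>1/2$ and $a\geq1$. There is $\eps_0=\eps_0(s,a)>0$ with the following property. Let $0<\mu\leq\eps\leq\eps_0$ and $T\leq\eps^{-a}$, and let $u$ be a smooth solution to \eqref{eq:GPmu} such that $\Sc(u(t))\leq\eps$ on $[0,T]$. Then, for all $t\in[0,T]$,
\begin{gather}
 \Sc(u(t))^2\leq\Sc(u(0))^2+2\eps^{5/2},\label{eq:almost}\\
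 \big\|P_{>1}u(t)-e^{-itH}P_{>1}u(0)\big\|_{H^s}\leq\eps^{3/2}.\label{eq:linear}
\end{gather}
\end{proposition}

Since $s>1/2$, the quantity $\Sc(u_0^\mu)$ is bounded by a positive power of $\mu$. As $a$ is arbitrary, Theorem~\ref{thm:main} follows by undoing the scaling, and most of the paper is concerned with Proposition~\ref{prop:almost}.

\begin{remark}
Although $\eps$ is small, the dynamics is fully nonlinear at frequencies of order $\eps^2$ and below, where the vortex rings live. We do not describe this part of the solution. We only use its local energy balance.
\end{remark}

\section{Local theory and linear estimates}\label{sec:linear}

We fix the numerical constant $\Gamma=2^{20}$ and set $A_K=\{K/4\leq|\xi|\leq4K\}$. Let $k$ be a radial function of integral $1$, with spectrum in $B(0,1/\Gamma)$, and comparable to $\langle x\rangle^{-4}$. It is obtained by convolving $\langle x\rangle^{-4}$ with a nonnegative Schwartz function of small spectrum. We write $k_\rho=\rho^3k(\rho\,\cdot)$. If $g$ is bounded with spectrum in a ball of radius $8\rho$, centered at the origin for the second inequality, then
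\begin{equation}\label{eq:kernel}
 |g|^2\leq C\,k_\rho*|g|^2,\qquad k_\rho*|\nabla g|^2\leq C\rho^2\,k_\rho*|g|^2,
\end{equation}
with an absolute constant. This follows from a reproducing formula and the Cauchy-Schwarz inequality, since $\omega=\langle x\rangle^{-10}$ satisfies $\omega+\omega*k\leq Ck$.

\subsection{Cauchy theory and bounds at fixed time}

\begin{proposition}\label{prop:local}
Let $s>1/2$ and $v_0\in H^s$. There are $T=T(s,\phi_*,\|v_0\|_{H^s})>0$ and a unique solution $\phi_*+v_*$ to \eqref{eq:GP} with $v_*\in C([-T,T];H^s)\cap L^5([-T,T]\times\R^3)$. The map $v_0\mapsto v_*$ is Lipschitz on balls, and $v_*\in C^\infty([-T,T];H^\infty)$ if $v_0\in H^\infty$.
\end{proposition}

\begin{proof}
This is the subcritical argument of \cite{CW}. The right hand side of the equation for $v_*$ is the sum of a fixed function of $H^\infty$ and of terms of degree one, two and three in $(v_*,\overline{v_*})$, whose coefficients are bounded with all their derivatives. For $T\leq1$, the norms of $v_*$ in $L^5_{t,x}$ and $L^{5/2}_{t,x}$ are at most $CT^\alpha$ times its norm in $L^\infty_tH^s\cap L^2_tW^{s,6}$, where $\alpha=\alpha(s)>0$. For $s'\geq0$, we put the linear terms in $L^1_tH^{s'}$. By the fractional Leibniz rule, the other ones are bounded in $L^{10/7}_tW^{s',10/7}$ by
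\[ C\big(\|v_*\|_{L^{5/2}_{t,x}}+\|v_*\|_{L^5_{t,x}}^2\big)\|v_*\|_{L^{10/3}_tW^{s',10/3}}, \]
and differences are estimated in the same way. Strichartz estimates then give a contraction for $s'=s$, uniqueness for $s'=0$ and persistence of regularity for $s'>s$.
\end{proof}

\begin{lemma}\label{lem:fixed}
Let $\Sc(f)\leq\eps$, with $\mu\leq\eps\leq1$. For $M\leq1$ and for all $K$,
\[ \|P_{>M}f\|_{H^s}+\|P_{\leq M}f\|_{L^\infty}+\Ec_\mu(P_{\leq M}f)^{1/2}\leq C_{s,M}\,\eps,\qquad \|P_{\leq K}F(f)\|_{L^2}\leq C_s(1+K)^{3/2}\eps^2 . \]
\end{lemma}

\begin{proof}
Let $g=P_{\leq1}f$ and $w=P_{>1}f$. The first term is bounded thanks to $\|\nabla g\|_{L^2}+\|w\|_{H^s}\lesssim\eps$. Since $(|g|-\mu)^2\leq||g|^2-\mu^2|$, we have $|g|-\mu\in L^4$, so that $\||g|-\mu\|_{L^6}\lesssim\eps$ by Sobolev's inequality. As $\|\nabla g\|_{L^\infty}\lesssim\eps$ by Bernstein's inequality, we get $\|g\|_{L^\infty}\lesssim\eps$. The function $P_{\leq M}f-g=w-P_{>M}f$ has spectrum in $B(0,2)$ and is $O(\eps)$ in $L^2$, hence in $H^2$. This gives the next two bounds. Finally $\|F(g)\|_{L^2}\lesssim\eps^2$ and $|F(f)-F(g)|\lesssim\eps^2|w|+|w|^3$, and we conclude by $H^s\subset L^3$ and Bernstein's inequality from $L^1$ to $L^2$.
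\end{proof}

\subsection{A Stein-Tomas estimate with transported weights}

\begin{proposition}\label{prop:ST}
For every $\theta>0$ there are $\delta\in(0,1)$ and $C>0$ such that the following holds. Let $I=[t_0,t_1]$, $K\geq\mu/\delta$ and $c\in\R^3$ with $|c|\leq\Gamma K$. Let the density $\varrho\geq0$ and the vector field $J$ be of class $C^1$ on $I\times\R^3$, with
\[ |J-c\varrho|\leq\delta K\varrho,\qquad m\coloneqq\|\varrho(t_0)\|_{L^1}+\|\partial_t\varrho+\dive J\|_{L^1(I\times\R^3)}<+\infty. \]
Then, for every $f\in L^2$ with spectrum in $A_K\cap\{|2\xi-c|\geq K/\Gamma\}$,
\[ \int_I\int_{\R^3}\varrho^{1/2}\,|e^{-itH}f|^2\leq C(1+K^2|I|)^\theta\left(\frac mK\right)^{1/2}\|f\|_{L^2}^2 . \]
\end{proposition}

Up to the loss $\theta$, this is the Stein-Tomas inequality for the sphere when $\varrho$ does not depend on time, and an asymmetric form of Tao's bilinear restriction estimate \cite{Tao} when $\varrho$ is the density of a free wave. We follow the dyadic $TT^*$ argument of Tomas \cite{To}, after writing the weight as a superposition of trajectories. The use of local conservation laws to obtain space-time bounds is in the spirit of \cite{PV}.

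\begin{proof}
By scaling we take $K=1$, so that $\mu\leq\delta$. Adding $\alpha k(x-ct)$ to $\varrho$ and $\alpha c\,k(x-ct)$ to $J$, and letting $\alpha\to0^+$ at the end, we may assume that $\varrho>0$. Let $\chi$ be a real cutoff, with uniform bounds on its derivatives, equal to $1$ on $A_1\cap\{|2\xi-c|\geq1/\Gamma\}$ and supported in $\{1/5\leq|\xi|\leq5,\ |2\xi-c|\geq1/(2\Gamma)\}$. After modifying $H$ outside the support of $\chi$, we may assume that $H-|\xi|^2$ has compact support and is $O(\delta^2)$ with all its derivatives. Set
\[ \Kc(t,x)=(2\pi)^{-3}\int_{\R^3}e^{i(x\cdot\xi-tH(\xi))}\chi(\xi)^2\dd\xi=\sum_{R\geq1}\Kc_R(t,x), \]
where $R$ is dyadic and $\Kc_R$ is smoothly cut off to $R/2\leq|t|\leq2R$, or to $|t|\leq2$ if $R=1$. We identify kernels with convolution operators in $(t,x)$. By the $TT^*$ argument, we must bound $\varrho^{1/4}\Kc\varrho^{1/4}$ on $L^2(I\times\R^3)$.

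\medskip
\textbf{(Two curves).} Let $\gamma,\tilde\gamma:I\to\R^3$ be $C^1$ curves whose velocities stay within $\delta$ of $c$. We claim that the operator on $L^2(I)$ with kernel $\Kc_R(t-\sigma,\gamma(t)-\tilde\gamma(\sigma))$ has norm
\begin{equation}\label{eq:curves}
 O(R^{-1+\theta}).
\end{equation}
This is clear for $R=1$. For $|t|\geq1$, the stationary phase formula gives, uniformly in $x$,
\begin{equation}\label{eq:phase}
 \Kc(t,x)=|t|^{-3/2}e^{itH^*(x/t)}\beta_\pm(x/t)+O(|t|^{-5/2}),
\end{equation}
where $H^*$ is the Legendre transform of $H$, the sign is that of $t$, and $\beta_\pm$ is smooth and supported in $\nabla H(\operatorname{supp}\chi)$. The remainder contributes $O(R^{-3/2})$ by Schur's test.

For the main term, we cut $I$ into intervals of length $\delta R$, each of which interacts with $O(1/\delta)$ others. Consider a pair of intervals on which the main term does not vanish identically, and put $y=(\gamma(t)-\tilde\gamma(\sigma))/(t-\sigma)$. On this pair, $t-\sigma$ varies by $O(\delta R)$ and $y$ by $O(\delta)$, with constants depending only on $\Gamma$. In particular $|y-c|\geq1/(4\Gamma)$ if $\delta$ is small. The phase $\Phi=(t-\sigma)H^*(y)$ satisfies
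\[ \partial_t\partial_\sigma\Phi=-\frac1{t-\sigma}\nabla^2H^*(y)\big[\gamma'(t)-y,\ \tilde\gamma'(\sigma)-y\big]=\lambda(1+O(\delta)), \]
for a constant $\lambda$ with $|\lambda|\sim1/R$, because $\nabla^2H^*=\frac12\mathrm{Id}+O(\delta^2)$. The amplitude is $R^{-3/2}$ times a smooth compactly supported function of $(t-\sigma,\gamma(t)-\tilde\gamma(\sigma))/R$. By Fourier inversion, this function is an absolutely convergent superposition of products of a unimodular function of $t$ by a unimodular function of $\sigma$. For $\delta$ small, Lemma~\ref{lem:osc} thus gives the bound $CR^{-3/2}R^{1/2+\theta}$, which proves \eqref{eq:curves}.

\medskip
\textbf{(Superposition).} The field $J/\varrho$ is bounded and $C^1$. Let $\gamma_{\tau,y}$ be its trajectory passing through $y$ at time $\tau$. With $r=\partial_t\varrho+\dive J$, consider the measure
\[ \dd\pi(\tau,y)=\varrho(t_0,y)\,\delta_{t_0}(\dd\tau)\,\dd y+|r(\tau,y)|\,\dd\tau\,\dd y \]
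of total mass $m$. Let $\tilde\varrho$ solve the continuity equation with velocity $J/\varrho$, initial value $\varrho(t_0)$ and source $|r|$. By the method of characteristics, $\tilde\varrho\geq\varrho$ and
\[ \int_I\int_{\R^3}g\,\tilde\varrho=\int\left(\int_\tau^{t_1}g(t,\gamma_{\tau,y}(t))\,\dd t\right)\dd\pi(\tau,y). \]
We apply \eqref{eq:curves} to each pair of trajectories and use the Cauchy-Schwarz inequality with respect to $\pi$. This yields
\[ |\langle\Kc_R(\tilde\varrho g),\tilde\varrho h\rangle|\leq CR^{-1+\theta}m\,\|\tilde\varrho^{1/2}g\|_{L^2}\|\tilde\varrho^{1/2}h\|_{L^2}, \]
and hence $\|\varrho^{1/2}\Kc_R\varrho^{1/2}\|\leq CmR^{-1+\theta}$.

\medskip
\textbf{(Interpolation).} Since $e^{-itH}$ is unitary, $\|\Kc_R\|\leq CR$. The three lines theorem, applied to $\varrho^{z/2}\Kc_R\varrho^{z/2}$, gives $\|\varrho^{1/4}\Kc_R\varrho^{1/4}\|\leq Cm^{1/2}R^{\theta/2}$. It remains to sum over $R\leq2(1+|I|)$.
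\end{proof}

\subsection{Atomic norms}

We use a variant of the space $U^2$, see \cite{HHK}. Let $I=[t_0,t_1]$ and $K>M\geq\mu/\delta$. A \emph{pure atom} of frequency $K$ is a function
\[ z=\sum_j\mathbf 1_{I_j}(t)\,e^{-itH}f_j,\qquad \sum_j\|f_j\|_{L^2}^2\leq1, \]
where $(I_j)$ is a finite partition of $I$ into intervals and the $f_j$ have spectrum in $A_K$. An \emph{$M$-atom} is a function $qz$ or $q\bar z$, where $z$ is a pure atom, $|q|\leq1$, and $q(t)$ has spectrum in $B(0,M/\Gamma)$ for all $t$. We define $X^M_K(I)$ by taking as unit ball the closed convex hull of the $M$-atoms of frequency $K$ in $L^2(I\times\R^3)$.

This norm is subadditive with respect to $I$. It is invariant under conjugation and space translations, so that convolutions with $L^1(\R^3)$ kernels are bounded. If $q(t)$ has spectrum in $B(0,(L-M)/\Gamma)$, then
\begin{equation}\label{eq:mult}
 \|qw\|_{X_K^L(I)}\leq\|q\|_{L^\infty}\|w\|_{X_K^M(I)} .
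\end{equation}
The dispersive bound contained in \eqref{eq:phase}, with $c=0$, gives the usual Strichartz estimates for $e^{-itH}$ on $A_K$. With Bernstein's inequality, we infer
\begin{equation}\label{eq:Str}
 \|w\|_{L^\infty_tL^2_x}\leq\|w\|_{X_K^M(I)},\qquad \|w\|_{L^p_{t,x}}\leq CK^{\frac32-\frac5p}\|w\|_{X_K^M(I)}\quad\text{for }\frac{10}3\leq p\leq\infty .
\end{equation}
Below, $z^\pm$ stands for $z$ or $\bar z$.

\begin{lemma}\label{lem:three}
Let $\theta>0$, and let $\delta$ be given by Proposition~\ref{prop:ST}. Let $z_1,z_2,z_3$ be pure atoms of frequencies $\mu/\delta\leq K_1\leq K_2\leq K_3$, and let $|q|\leq1$ have spectrum in $B(0,2^{-6}K_3)$. Then
\[ \left|\int_I\int_{\R^3}q\,z_1^\pm z_2^\pm z_3^\pm\right|\leq C_\theta\,K_3^{-1/2}(1+K_3^2|I|)^\theta . \]
\end{lemma}

\begin{proof}
We first show that a free wave provides a weight. Let $w=e^{-itH}f$ have spectrum in $B(\xi_0,\rho)$, with $\rho\leq|\xi_0|/4$ and $|\xi_0|\geq\mu$, and set $c=\nabla H(\xi_0)$. Then $\partial_t|w|^2+\dive j=0$, where $j$ is the sesquilinear Fourier multiplier of symbol $\int_0^1\nabla H(\tau\xi+(1-\tau)\xi')\,\dd\tau$ applied to $(w,w)$. On $B(\xi_0,2\rho)^2$, the difference between this symbol and $c$ has derivatives of order $n\geq0$ bounded by $C_n\rho^{1-n}$. Hence $|j-c|w|^2|\leq C\rho\,\omega_\rho*|w|^2$, with $\omega_\rho=\rho^3\omega(\rho\,\cdot)$. The functions $\varrho=k_\rho*|w|^2$ and $J=k_\rho*j$ therefore satisfy
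\begin{equation}\label{eq:wave}
 |w|^2\leq C\varrho,\qquad\partial_t\varrho+\dive J=0,\qquad|J-c\varrho|\leq C\rho\varrho,\qquad\|\varrho(t)\|_{L^1}=\|f\|_{L^2}^2 .
\end{equation}
By summing over the $f_j$, the same holds for a pure atom with spectrum in $B(\xi_0,\rho)$, with mass at most $1$.

The integral in the statement vanishes unless $K_2\geq2^{-5}K_3$. We cut the spectrum of each $z_i$ into cubes of side $\delta'K_i$, where $\delta'$ is a small absolute multiple of $\delta$. The pieces are pure atoms and their number depends only on $\theta$. We may thus assume that the spectrum of $z_i$ lies in one cube, in which we pick $\xi_i\in A_{K_i}$.

We now select one of the three waves. If $K_1\leq2^{-12}K_3$, then $|\xi_1|\leq K_2/32$ and we select $z_1$. Otherwise, we use that the integral vanishes unless $|\pm\xi_1\pm\xi_2\pm\xi_3|\leq K_3/32$ for some choice of signs. As $|\xi_3|\geq K_3/4$, the points $\xi_1,\xi_2$ cannot both be within $K_3/16$ of $\xi_3$. Hence one of the three points is at distance at least $K_3/32$ from the other two, and we select the corresponding wave.

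In both cases, let $\varrho,J,c$ be given by \eqref{eq:wave} for the selected wave. Since $\nabla H(\xi)=2\xi(1+O(\delta^2))$ on $A_{K_i}$, Proposition~\ref{prop:ST} applies to the free waves which make up each of the two other atoms, say $z'$ and $z''$. We conclude with
\[ \iint|z_1z_2z_3|\leq C\left(\iint\varrho^{1/2}|z'|^2\right)^{1/2}\left(\iint\varrho^{1/2}|z''|^2\right)^{1/2}. \qedhere \]
\end{proof}

The next lemma is proven by the argument of Christ and Kiselev \cite{ChK}.

\begin{lemma}\label{lem:Duhamel}
Let $Z\in C^1(I;L^2)$ have spectrum in $A_K$ and solve $(i\partial_t-H)Z=G+\tilde G$. Assume that $|\iint G\bar z|\leq\alpha$ for every pure atom $z$ of frequency $K$. Then, for every integer $p\geq1$,
\[ \big\|Z-e^{-i(t-t_0)H}Z(t_0)\big\|_{X^M_K(I)}\leq C\left(p\alpha+\|\tilde G\|_{L^{10/7}_{t,x}}+2^{-p/2}|I|^{1/2}\|G+\tilde G\|_{L^2_{t,x}}\right). \]
\end{lemma}

\begin{proof}
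We normalize the measures $\dd t$ and $\|\tilde G(t)\|_{L^{10/7}}^{10/7}\dd t$ on $I$, omitting the second one if it vanishes. For $j\geq0$, we cut $I$ into $2^j$ intervals of equal mass for their sum. Let $Z_j$ be the function which, on each of these intervals, is the free evolution of the value of $Z$ at the left endpoint. Then $Z_j\to Z$ in $L^\infty_tL^2_x$. Moreover $Z_j-Z_{j-1}$ is $d_j$ times a pure atom, where $d_j$ is the $\ell^2$ norm of the $L^2$ increments of $e^{itH}Z$ over the $2^j$ intervals.

By duality, $d_j$ is obtained by testing $G+\tilde G$ against a pure atom built on these intervals. The Strichartz estimate on each interval gives
\[ d_j\leq\alpha+C2^{j/2}2^{-7j/10}\|\tilde G\|_{L^{10/7}_{t,x}}. \]
The Cauchy-Schwarz inequality also gives $d_j\leq(2^{1-j}|I|)^{1/2}\|G+\tilde G\|_{L^2_{t,x}}$. We sum the first bound over $1\leq j\leq p$ and the second one over $j>p$.
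\end{proof}

\section{Almost conservation and global existence}\label{sec:proof}

Until the end of the proof of Proposition~\ref{prop:almost}, $u$ satisfies its assumptions. Implicit constants depend only on $s$ and $a$, and $\eps_0$ is small in terms of them. We write
\[ \phi_M=P_{\leq M}u,\qquad v_M=P_{>M}u,\qquad u_K=P_Ku. \]
When $M$ is fixed, we abbreviate $\phi=\phi_M$, $v=v_M$ and $\eta=|\phi|^2-\mu^2$. Then $F(u)=F(\phi)+F_1+F_2+F_3$, where
\[ F_1=(\mu^2+2\eta)v+\phi^2\bar v,\qquad F_2=2\phi|v|^2+\bar\phi v^2,\qquad F_3=|v|^2v . \]

\subsection{Energy balance law of the background}

The background solves $i\partial_t\phi=Y-\Dc_M$, with
\[ Y=-\Delta\phi+F(\phi),\qquad\Dc_M=F(\phi)-P_{\leq M}F(u)=|\phi|^2\phi-P_{\leq M}(|u|^2u). \]
Its energy density $e_M=|\nabla\phi|^2+\frac12\eta^2$ satisfies $\partial_te_M=2\Re(\nabla\bar\phi\cdot\nabla\partial_t\phi+\overline{F(\phi)}\partial_t\phi)$, that is
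\begin{equation}\label{eq:balance}
 \partial_te_M+\dive j_M=r_M,\qquad j_M=2\Re(iY\nabla\bar\phi),\qquad r_M=2\Re\big(i\nabla\bar\phi\cdot\nabla\Dc_M+i\overline{F(\phi)}\Dc_M\big).
\end{equation}
We set $\varrho_M=k_M*e_M$ and $J_M=k_M*j_M$. If $\|\phi\|_{L^\infty}\leq M\leq1$, then \eqref{eq:kernel} gives $k_M*|Y|^2\leq CM^2\varrho_M$. Hence, with an absolute constant $C_1$,
\begin{equation}\label{eq:speed}
 |J_M|\leq C_1M\varrho_M,\qquad|\eta|+|\nabla\phi|+|\Delta\phi|+|F(\phi)|\leq C_1\varrho_M^{1/2}.
\end{equation}

We now choose the parameters. Let $\theta=1/(10a)$ and let $\delta$ be given by Proposition~\ref{prop:ST}. Fix a dyadic $\Lambda\geq\max(\Gamma^2,\Gamma C_1/\delta)$, and set
\[ n_*=\lceil10a\rceil,\qquad M_n=\Lambda^{n-n_*}\quad\text{for }0\leq n\leq n_* . \]
These numbers depend only on $a$. By Lemma~\ref{lem:fixed}, we may assume that $\mu\leq\delta M_0$ and $\|\phi_{M_n}\|_{L^\infty}\leq M_n$ for all $n$. We prove the following property by induction on $n$.

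\medskip
\noindent$(\Pc_n)$ \emph{For every interval $I\subset[0,T]$ with $|I|\leq\eps^{-n/10}$, and with $M=M_n$,}
\[ \bigg(\sum_{K>M}K^{2s}\|u_K\|_{X_K^M(I)}^2\bigg)^{1/2}\lesssim\eps,\qquad\|k_M*r_M\|_{L^1(I\times\R^3)}\leq\eps^{5/2}. \]

\subsection{Short times}

\begin{lemma}\label{lem:init}
Property $(\Pc_0)$ holds.
\end{lemma}

\begin{proof}
Let $M=M_0$ and $|I|\leq1$. By Lemma~\ref{lem:fixed} we have $\|\Dc_M\|_{H^1}\lesssim\eps^2$, so that $\|r_M(t)\|_{L^1}\lesssim\eps^3$. This gives the second bound. For the first one, we write for $K>M$
\[ (i\partial_t-H)u_K=\big[(-\Delta-H)u_K+P_KF(\phi)+P_KF_1\big]+P_K(F_2+F_3). \]
The bracket is the image by $P_K$ of a function which is $O(\eps)$ in $L^\infty_tH^s$. By Duhamel's formula, its contribution to $\|u_K\|_{X_K^M}$ is at most its norm in $L^1_tL^2_x$.

Let $v'=\sum_{M<K'\leq K/32}u_{K'}$. If $v$ is replaced by $v'$, then $P_KF_2$ and $P_KF_3$ vanish. Hence H\"older's inequality gives, on any time interval and for any $M$,
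\begin{equation}\label{eq:cubic}
 \|P_KF_3\|_{L^{10/7}_{t,x}}\lesssim\bigg(\sum_{K'>M}\|u_{K'}\|_{L^5_{t,x}}\bigg)^2\sum_{K'>\max(M,K/32)}\|u_{K'}\|_{L^{10/3}_{t,x}} .
\end{equation}
The same bound holds for $P_KF_2$ with the squared factor replaced by $\|v\|_{L^{5/2}_{t,x}}+\|v'\|_{L^{5/2}_{t,x}}$, which is $O(\eps)$ since $|I|\leq1$. Let
\[ \Sigma=\sum_{K>M}\|u_K\|_{L^5_{t,x}}+\bigg(\sum_{K>M}K^{2s}\|u_K\|_{L^{10/3}_{t,x}}^2\bigg)^{1/2}. \]
We use \eqref{eq:Str} with $s>1/2$, then Lemma~\ref{lem:Duhamel} with $G=0$ and $p\to\infty$, and Schur's test. We get
\[ \Sigma\lesssim\bigg(\sum_{K>M}K^{2s}\|u_K\|_{X_K^M(I)}^2\bigg)^{1/2}\lesssim\eps+(\eps+\Sigma^2)\Sigma . \]
Since $u$ is smooth, $\Sigma$ depends continuously on $I$ and tends to $0$ with $|I|$. Therefore $\Sigma\lesssim\eps$, and the result follows.
\end{proof}

\subsection{Space-time estimates on longer intervals}

We assume $(\Pc_n)$ for some $n<n_*$, and set $M=M_n$, $L=M_{n+1}=\Lambda M$ and $\varrho=\varrho_M$. Let $I=[t_0,t_1]\subset[0,T]$ with $|I|\leq\eps^{-(n+1)/10}$, and write $x_K=\|u_K\|_{X^M_K(I)}$ for $K>M$. All space-time norms are taken on $I\times\R^3$. We apply $(\Pc_n)$ on at most $2\eps^{-1/10}$ subintervals. As $s>1/2$, this yields
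\begin{equation}\label{eq:apriori}
 \bigg(\sum_{K>M}K^{2s}x_K^2\bigg)^{1/2}+\sum_{K>M}(1+K^{1/2})x_K\lesssim\eps^{9/10},\qquad\|\varrho(t_0)\|_{L^1}+\|k_M*r_M\|_{L^1_{t,x}}\lesssim\eps^2 .
\end{equation}

By the choice of $\theta$, we have $K^{-1/2}(1+K^2|I|)^\theta\lesssim\eps^{-1/10}K^{-1/4}$ for $K\geq M_0$. If $K\geq L/\Gamma$, then $|J_M|\leq\delta K\varrho$ by \eqref{eq:speed}. Proposition~\ref{prop:ST} with $c=0$, applied to atoms, then gives
\begin{equation}\label{eq:two}
 \iint\varrho^{1/2}|w|^2\lesssim\eps^{9/10}K^{-1/4}\|w\|_{X_K^M(I)}^2\qquad\text{for }K\geq L/\Gamma .
\end{equation}
Next, let $K_1,K_2,K_3>M$ with $K_{\max}\coloneqq\max K_i\geq2^{-6}L$, and let $q$ have spectrum in $B(0,2L/\Gamma)$. The product of $q$ with the coefficients of three $M$-atoms has spectrum in $B(0,2^{-6}K_{\max})$. Hence Lemma~\ref{lem:three} gives
\begin{equation}\label{eq:three}
 \left|\iint q\,w_1w_2w_3\right|\lesssim\eps^{-1/10}K_{\max}^{-1/4}\|q\|_{L^\infty}\prod_{i=1}^3\|w_i\|_{X^M_{K_i}(I)} .
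\end{equation}

Estimates \eqref{eq:two} and \eqref{eq:three} remain true when each factor is translated in space. They therefore apply to \emph{averages} of products, by which we mean integrals of products of translates against a measure of total variation $O(1)$. Fourier multipliers with kernels bounded in $L^1$ produce such averages. So do commutators: if $P$ is the convolution with $\ell$, then
\begin{equation}\label{eq:comm}
 [P,g]w(x)=-\int_0^1\int_{\R^3}\ell(h)\,h\cdot\nabla g(x-\tau h)\,w(x-h)\,\dd h\,\dd\tau .
\end{equation}
We use this formula with $g\in\{\phi^2,|\phi|^2,\bar\phi^2\}$, for which $|\nabla g|\lesssim\varrho^{1/2}$.

\subsection{Commutator estimates}

\begin{lemma}\label{lem:defect}
We have $\|k_L*r_L\|_{L^1_{t,x}}\lesssim\eps^{13/5}$.
\end{lemma}

\begin{proof}
By duality, it suffices to bound $\iint q\,r_L$ when $|q|\leq1$ and $q$ has spectrum in $B(0,L/\Gamma)$. Let $P=P_{\leq L}$, so that $P\phi=\phi$. The function $\Dc_L$ is the value at $(u,u,u)$ of
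\[ \Dc(f,g,h)=Pf\,\overline{Pg}\,Ph-P(f\bar gh), \]
and $r_L$ is made of the two products $\nabla\overline{Pu}\cdot\nabla\Dc_L$ and $\overline{F(Pu)}\Dc_L$. The gradients act on functions with spectrum in $B(0,6)$, hence as convolutions with a fixed $L^1$ kernel.

We insert $u=\phi+\sum_{K>M}u_K$ and sort the terms according to their degree $\nu$ in $v$. Note that $\Dc$ vanishes when its three arguments have spectrum in $B(0,L/3)$. Thus, in every nonzero term, one argument of $\Dc$ is some $u_K$ with $K\geq L/4$. In particular there is no term with $\nu=0$.

If $\nu=1$, the spectrum of the integrand does not contain the origin, since $q$ and the factors $\phi$ shift frequencies by at most $2L/\Gamma$. The integral vanishes.

If $\nu=2$, the same observation shows that the two frequencies are both at least $L/32$. When both factors $v$ are in $\Dc$, the first factor of the product is $\nabla\bar\phi$ or $\overline{F(\phi)}$, which is $O(\varrho^{1/2})$ by \eqref{eq:speed}. When only one of them is in $\Dc$, then $\Dc$ reduces to $-[P,|\phi|^2]u_K$ or $-[P,\phi^2]\overline{u_K}$, and \eqref{eq:comm} provides a factor $O(\varrho^{1/2})$. The other factors $\phi$ are bounded. By \eqref{eq:two}, \eqref{eq:apriori} and the Cauchy-Schwarz inequality, these terms contribute
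\[ O\Big(\eps^{9/10}\big(\textstyle\sum_Kx_K\big)^2\Big)=O(\eps^{27/10}). \]

If $\nu=3$, we gather $q$ and the factors $\phi$ into one coefficient. By \eqref{eq:three}, these terms contribute
\[ O\Big(\eps^{-1/10}\big(\textstyle\sum_Kx_K\big)^3\Big)=O(\eps^{13/5}). \]

If $\nu\geq4$, we do not decompose $v$. At most three of the factors $v$ are not of the form $Pv$, and $\|Pv\|_{L^\infty}\lesssim1$. By \eqref{eq:Str} and \eqref{eq:apriori}, these terms contribute $O(\|v\|_{L^4_{t,x}}^4)=O(\eps^{18/5})$.
\end{proof}

\subsection{Bogoliubov transformation of the remainder}

The term $\phi^2\bar v$ in $F_1$ is not controlled by $\varrho^{1/2}$, even after subtraction of a constant, because the phase of $\phi$ may decay slowly. We remove it by adapting the usual diagonalization around a constant state \cite{GNT}.

\begin{lemma}\label{lem:high}
We have
\[ \bigg(\sum_{K>L}K^{2s}\big\|u_K-e^{-i(t-t_0)H}u_K(t_0)\big\|^2_{X^L_K(I)}\bigg)^{1/2}\lesssim\eps^{8/5}. \]
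\end{lemma}

\begin{proof}
Let $K>L$, $w=u_K=P_Kv$ and $y_K=\sum_{K'\geq K/32}x_{K'}$. Since $P_KF(\phi)=0$, we have, with $A=-\Delta+\mu^2$,
\[ i\partial_tw=Aw+\phi^2\bar w+\Nc_1+\Nc_2+\Nc_3, \]
where
\[ \Nc_1=2P_K(\eta v)+[P_K,\phi^2]\bar v,\qquad\Nc_2=P_KF_2,\qquad\Nc_3=P_KF_3 . \]
We also write $i\partial_t\phi=Y_1+Y_2+Y_3$, where
\[ Y_1=-\Delta\phi+P_{\leq M}F(\phi),\qquad Y_2=P_{\leq M}F_1,\qquad Y_3=P_{\leq M}(F_2+F_3). \]
Let $W=(A+H)^{-1}$. From $H^2=A^2-\mu^4$ we get $A-\mu^4W=H$ and $1-AW=HW$. The function
\[ Z=w+\phi^2W\bar w \]
has spectrum in $A_K$, and these two identities give $(i\partial_t-H)Z=G_0+G_1+G_2+G_3$, with
\begin{align*}
 G_0&=-[H,\phi^2]W\bar w-\phi^2[W,\bar\phi^2]w-\eta(|\phi|^2+\mu^2)Ww,\\
 G_j&=\Nc_j-\phi^2W\overline{\Nc_j}+2\phi Y_jW\bar w,\qquad j=1,2,3 .
\end{align*}
Here $H$ and $W$ only act on functions with spectrum in $A_K$. We may thus replace $K^{-2}H$ and $K^2W$ by convolutions with kernels $K^3\ell(K\cdot)$, where $\ell$ stays in a bounded set of the Schwartz class. Let $z$ be a pure atom of frequency $K$.

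By \eqref{eq:speed} and \eqref{eq:comm}, $G_0+G_1$ is a finite sum of averages of products of a function which is $O(\varrho^{1/2})$, of bounded functions, and of one factor $u_{K'}^\pm$ with $K/8\leq K'\leq8K$. Hence \eqref{eq:two} gives
\[ \left|\iint(G_0+G_1)\bar z\right|\lesssim\eps^{9/10}K^{-1/4}y_K . \]
The term $G_2$ is a sum of averages of products $q\,u_{K_1}^\pm u_{K_2}^\pm$, where $q$ is bounded with spectrum in $B(0,6M)$ and $\max(K_1,K_2)\geq K/32$. Hence \eqref{eq:three} and \eqref{eq:apriori} give
\[ \left|\iint G_2\bar z\right|\lesssim\eps^{4/5}K^{-1/4}y_K . \]
For $G_3$, we note that $\sum_{K'>M}\|u_{K'}\|_{L^5_{t,x}}\lesssim\eps^{9/10}$ by \eqref{eq:Str} and \eqref{eq:apriori}. Bernstein's inequality gives
\[ \|Y_3\|_{L^{5/2}_{t,x}}\lesssim\|F_2\|_{L^{5/2}_{t,x}}+\|F_3\|_{L^{5/2}_tL^{10/9}_x}\lesssim\|v\|_{L^5_{t,x}}^2\big(1+\|v\|_{L^\infty_tL^2_x}\big)\lesssim\eps^{9/5}. \]
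Together with \eqref{eq:cubic}, this shows that $\|G_3\|_{L^{10/7}_{t,x}}\lesssim\eps^{9/5}y_K$.

Finally, Lemma~\ref{lem:fixed} and \eqref{eq:GPmu} give $\|\partial_tw\|_{L^2}\lesssim(1+K)^2$ and $\|\partial_t\phi\|_{L^\infty}\lesssim1$. We deduce the crude bound $\|(i\partial_t-H)Z\|_{L^\infty_tL^2_x}\lesssim(1+K)^2$. We apply Lemma~\ref{lem:Duhamel} with $G=G_0+G_1+G_2$, $\tilde G=G_3$, and $p$ a large multiple of $\log((2+K)/\eps)$. As $|I|\leq\eps^{-a}$ and $pK^{-1/4}\lesssim\eps^{-1/10}$, we obtain
\[ \big\|Z-e^{-i(t-t_0)H}Z(t_0)\big\|_{X^L_K(I)}\lesssim\eps^{7/10}y_K+\eps^2(1+K)^{-s-1}. \]
By \eqref{eq:mult} and $\|\phi\|_{L^\infty}\lesssim\eps$, we have $\|Z-w\|_{X_K^L(I)}+\|Z(t_0)-w(t_0)\|_{L^2}\lesssim\eps^2x_K$. The last estimate therefore holds with $w$ in place of $Z$. We conclude by Schur's test and \eqref{eq:apriori}, which give $\sum_{K>L}K^{2s}y_K^2\lesssim\eps^{9/5}$.
\end{proof}

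\subsection{Global estimates}

\begin{proof}[Proof of Proposition~\ref{prop:almost}]
The norm of $e^{-i(t-t_0)H}u_K(t_0)$ in $X_K^L(I)$ is at most $\|u_K(t_0)\|_{L^2}$. Hence Lemmas~\ref{lem:fixed}, \ref{lem:defect} and \ref{lem:high} show that $(\Pc_n)$ implies $(\Pc_{n+1})$ if $\eps_0$ is small. By Lemma~\ref{lem:init}, $(\Pc_{n_*-1})$ holds.

In the last step we have $L=1$, and we can take $I=[0,T]$. Lemma~\ref{lem:high} and \eqref{eq:Str} give \eqref{eq:linear}. As $e^{-itH}$ is an isometry, they also show that $\sum_{K>1}K^{2s}\|u_K(t)\|_{L^2}^2$ varies by $O(\eps^{13/5})$. Integrating \eqref{eq:balance}, we get
\[ |\Ec_\mu(\phi_1(t))-\Ec_\mu(\phi_1(0))|\leq\|k_1*r_1\|_{L^1([0,T]\times\R^3)}\leq\eps^{5/2}, \]
and \eqref{eq:almost} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By time reversal we only consider $t\geq0$. Let $b>0$. Constants now depend on $b$, $s$, $\phi_*$ and a bound for $\|v_0\|_{H^s}$. We first assume that $v_0\in H^\infty$, and let $u$ be the smooth solution given by Proposition~\ref{prop:local} on its maximal interval $[0,T^*)$.

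Let $N\geq1$ and $\mu=1/N$. By scaling,
\[ \Sc(u^\mu(N^2t))^2=N^{-1}\Ec(P_{\leq N}u(t))+N^{1-2s}\sum_{K>N}K^{2s}\|P_Ku(t)\|_{L^2}^2 . \]
We have $P_{\leq N}u_0=\phi_*+g$ with $g=P_{\leq N}v_0-P_{>N}\phi_*$. With $s_1=\min(s,1)$, the Sobolev and Bernstein inequalities give $\|g\|_{H^1}^2+\|g\|_{L^4}^4\lesssim N^{2-2s_1}$, so that $\Ec(P_{\leq N}u_0)\lesssim N^{2-2s_1}$. Hence there is $C_0\geq1$ such that
\[ \Sc(u_0^\mu)\leq\frac\eps2,\qquad\text{where}\quad\eps\coloneqq C_0N^{-(s_1-1/2)}\geq\mu . \]
We take $a=(b+3)/(s_1-1/2)$. For $N$ larger than some $N_0$, we have $\eps\leq\eps_0(s,a)$, $2\eps^{1/2}\leq1/4$ and $\eps^{-a}\geq N^{b+2}$. By \eqref{eq:almost} and a continuity argument,
\[ \Sc(u^\mu(N^2t))\leq\eps\qquad\text{for all }t\in[0,T^*)\text{ with }t\leq N^b . \]
For such times, Lemma~\ref{lem:fixed} and scaling give
\[ \Ec(P_{\leq N}u)+\|P_{\leq N}u\|_{L^\infty}\lesssim N,\qquad\|P_{>N}u\|_{H^s}\lesssim N^{s-1/2},\qquad\|\partial_tP_{\leq N}u\|_{L^2}\lesssim N^{3/2}. \]
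Since also $\|P_{\leq N}u-P_{\leq1}u\|_{H^1}\lesssim\|\nabla P_{\leq N}u\|_{L^2}$, we deduce that
\begin{equation}\label{eq:final}
 \|\nabla u(t)\|_{H^{s-1}}+\big\||P_{\leq1}u(t)|^2-1\big\|_{L^2}\lesssim N^{s+2},\qquad\|v_*(t)\|_{H^s}\lesssim(1+t)N^{s+2}.
\end{equation}
As $N$ is arbitrarily large, Proposition~\ref{prop:local} shows that $T^*=+\infty$. Taking $b=(s+2)/\kappa$ and the least $N\geq N_0$ with $N^b\geq t$, we obtain \eqref{eq:growth}.

To prove \eqref{eq:tail} we take $s=1$, so that $\eps=C_0N^{-1/2}$. For $N\geq N_0$ and $t\leq N^b$, estimate \eqref{eq:linear} and scaling give
\[ \|\nabla P_{>N}u(t)\|_{L^2}\leq\|\nabla P_{>N}u_0\|_{L^2}+N^{1/2}\eps^{3/2}, \]
and $N^{1/2}\eps^{3/2}=C_0^{3/2}N^{-1/4}$. The values $N<N_0$ are covered by \eqref{eq:growth}.

For general $v_0\in H^s$, we apply the above to the data $P_{\leq K}v_0$ and let $K\to+\infty$. The bounds \eqref{eq:final} are uniform in $K$. On any bounded time interval, Proposition~\ref{prop:local} can therefore be iterated a fixed number of times. This gives a global solution and the Lipschitz dependence on the data, while uniqueness is a local property. Estimates \eqref{eq:growth} and \eqref{eq:tail} pass to the limit.
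\end{proof}

\appendix
\section{Technical result on oscillatory integrals with rough phase}\label{app}

The trajectories in the proof of Proposition~\ref{prop:ST} have no controlled second derivative, so that we cannot integrate by parts. We argue instead by induction on scales, with a constant loss at each scale, as Guth did for the multilinear Kakeya inequality \cite{Gu}.

\begin{lemma}\label{lem:osc}
For every $\theta>0$ there are $\delta_1>0$ and $C>0$ with the following property. Let $I,I'$ be compact intervals and $\lambda\neq0$. Let $\Phi\in C^1(I\times I';\R)$ have a continuous mixed derivative such that $|\partial_t\partial_\sigma\Phi-\lambda|\leq\delta_1|\lambda|$. Then the operator $\Tc f(t)=\int_{I'}e^{i\Phi(t,\sigma)}f(\sigma)\,\dd\sigma$ satisfies
\[ \|\Tc\|_{L^2(I')\to L^2(I)}\leq C|\lambda|^{-1/2}\big(1+|\lambda||I||I'|\big)^\theta . \]
\end{lemma}

\begin{proof}
By scaling and conjugation we take $\lambda=1$. Fix an integer $n\geq2$ with $n^\theta\geq12$, and let $\delta_1=n^{-2}$. Let $c_l$ be the supremum of $\|\Tc\|$ over all admissible phases and all intervals with $|I||I'|=n^l$. We have $c_0\leq1$. Since $\Phi$ can be extended affinely in $t$, the number $c_l$ also bounds the norm for smaller rectangles. It thus suffices to prove that $c_{l+1}\leq12c_l$.

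Translations and the dilations $(t,\sigma)\mapsto(\alpha t,\sigma/\alpha)$ preserve the problem, so we may take $I=[0,n^l]$ and $I'=[0,n]$. With $f_j=f\mathbf 1_{[j,j+1)}$, we write
\[ \Tc f(t)=\sum_{j=0}^{n-1}e^{i\Phi(t,j)}g_j(t),\qquad g_j=e^{-i\Phi(\cdot,j)}\Tc f_j . \]
Since $\partial_t\Phi(t,\sigma)-\partial_t\Phi(t,j)=\int_j^\sigma\partial_t\partial_\sigma\Phi(t,\tau)\,\dd\tau$, Fubini's theorem gives
\[ |g_j'(t)|\leq2\int_j^{j+1}\big|\Tc(f_j\mathbf 1_{(\tau,+\infty)})(t)\big|\,\dd\tau . \]
Hence the vector $g=(g_j)$ satisfies $\|g\|_{L^2(I)}\leq c_l\|f\|_{L^2}$ and $\|g'\|_{L^2(I)}\leq2c_l\|f\|_{L^2}$.

On a unit interval $U=[t_0,t_0+1]\subset I$, we have
\[ |\Phi(t,j)-\Phi(t,0)-\Phi(t_0,j)+\Phi(t_0,0)-(t-t_0)j|\leq\delta_1n . \]
By Bessel's inequality, it follows that for every $h\in\C^n$,
\[ \Big\|\sum_jh_je^{i\Phi(\cdot,j)}\Big\|_{L^2(U)}\leq\big(\sqrt{2\pi}+\delta_1n^{3/2}\big)|h|\leq4|h| . \]
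For $t\in U$ we can write $g(t)=\int_Ug+\int_U\beta(t,\tau)g'(\tau)\,\dd\tau$, with a scalar kernel $|\beta|\leq1$. Minkowski's inequality then yields
\[ \|\Tc f\|_{L^2(U)}\leq4\big(\|g\|_{L^2(U)}+\|g'\|_{L^2(U)}\big). \]
Taking the $\ell^2$ norm over the $n^l$ unit intervals of $I$, we get $\|\Tc f\|_{L^2(I)}\leq12c_l\|f\|_{L^2}$.
\end{proof}

\end{document}
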